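\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\MM{\mathbb{M}}
\def\T{\mathcal{T}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\RR{\mathcal{R}}
\def\bp{\mathbf{p}}
\def\ff{\mathbf{f}}
\def\hh{\mathbf{h}}
\def\A{\mathbf{A}_{\mathbf{p}}}
\def\eps{\epsilon}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Stability for Convolution on Locally Compact Groups]{A Sharp Stability Theorem for Convolution on Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

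\begin{abstract}
Young's inequality on a locally compact group has the same optimal constant as on a certain Euclidean space, but it need not have maximizers. For the Heisenberg group and exponents at most 2, O'Neill gave a quantitative description of the near-maximizers. We give one for every locally compact group and all admissible exponents in $(1,\infty)$. A triple with deficit $\delta$ lies within Hellinger distance $O(\sqrt\delta)$ of a triple of Riemannian Gaussians on an almost flat homogeneous space of scalar curvature $O(\delta)$, and conversely. The constants depend on the group only through its noncompact dimension. The optimal $L^p$ stability exponents and a classification of all maximizers follow.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group with left Haar measure $dx$ and modular function $\Delta$, so that $\int F(x^{-1})\Delta(x^{-1})dx=\int F(x)dx$. Call $\bp\in(1,\infty)^3$ \emph{admissible} if $\sum_jp_j^{-1}=2$, and set $\theta_j=1-p_j^{-1}$, so that $\sum_j\theta_j=1$. For complex-valued $f_j\in L^{p_j}(G)$, the trilinear form of convolution is
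\[
\T(\ff)=\iint f_1(x_1)f_2(x_2)f_3(x_3)\,\Delta(x_2)^{\theta_1}\Delta(x_3)^{1-\theta_3}\,dx_1dx_2,\qquad x_3=(x_1x_2)^{-1}.
\]
Write $\Phi(\ff)=|\T(\ff)|/\prod_j\|f_j\|_{p_j}$. This ratio is preserved by the \emph{translations} $f_j(x)\mapsto f_j(u_jxu_{j+1}^{-1})$, with indices taken modulo 3.

By the Gleason--Yamabe theorem, some open subgroup of $G$, modulo a compact normal subgroup, is a connected Lie group. The codimension $n=n(G)$ of a maximal compact subgroup of that Lie group is the \emph{noncompact dimension} of $G$. It is well defined, and is unchanged on passing to open subgroups or to quotients by compact normal subgroups \cite{JTZ}. Young's inequality with its optimal constant reads
\begin{equation}\label{eq:young}
\Phi(\ff)\le\A^n,\qquad \A=\prod_j\theta_j^{\theta_j/2}(1-\theta_j)^{-(1-\theta_j)/2}.
\end{equation}
On $\R^n$ this is due to Beckner \cite{Beckner} and Brascamp and Lieb \cite{BL}. After work of Klein and Russo \cite{KR}, Nielsen \cite{Nielsen} and Satomi \cite{Satomi}, Wu and Yang \cite{WY} proved it for all second countable groups, to which the general case reduces. We study triples whose \emph{deficit} $\delta(\ff)=1-\A^{-n}\Phi(\ff)$ is small. A triple is \emph{normalized} if $\|f_j\|_{p_j}=1$ for all $j$.

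On $\R^n$, Christ showed that such triples are close to Gaussians \cite{ChristE}, and found the sharp rate when all $p_j\le2$ \cite{ChristSY}. Following Bennett and Christ \cite{BC}, Ammari \cite{Ammari} obtained sharp stability in Hellinger distance for nonnegative functions, all exponents and all extremizable Euclidean Brascamp--Lieb data. Ammari and Figalli \cite{AF} treated Euclidean data without maximizers. For groups with $n=0$, see \cite{Fournier,ET,CC}. On the Heisenberg group $\mathbb H^d=\{(x,t)\in\R^{2d}\times\R\}$ there are no maximizers. Christ \cite{ChristH} characterized the near-maximizers there, and O'Neill made the characterization quantitative. In dilation-invariant form, his result is the following.

\begin{theorem}[\cite{ONeill}]\label{thm:oneill}
Let $\K\subset(1,2)^3$ be a compact set of admissible exponents. There is $C=C(d,\K)$ such that if $\bp\in\K$ and $\delta(\ff)\le\eps^2$ on $\mathbb H^d$, then after a symmetry of $\T$,
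\[
\big\|f_j-c_je^{-(|Lx|^2+at^2)/2\theta_j+ibt}\big\|_{p_j}\le C\eps\|f_j\|_{p_j},\qquad \max(a^{1/2},|b|)\,\|L^{-1}\|^2\le C\eps,
\]
for some $c_j\in\mathbb C$, $L\in Gl(2d)$, $a>0$ and $b\in\R$.
\end{theorem}

He also treated $p_j=2$, without uniformity, and observed that the statement fails if some $p_j>2$. Our aim is to remove the restrictions on both the group and the exponents. We must first say what a Gaussian on $G$ is.

A \emph{geometry} for $G$ consists of
\begin{itemize}
\item a homogeneous space $X=G/K$, with $K$ compact, whose components are diffeomorphic to $\R^n$, together with a $G$-invariant Riemannian metric;
\item a $G$-equivariant principal bundle $\hat X\to X$ with fiber the unit circle $\TT$, together with a $G$-invariant connection, whose curvature we denote by $F$.
\end{itemize}
Geometries exist: take the preimage of a maximal compact subgroup of the Lie group above, and the trivial bundle. If $\hat y,\hat y'\in\hat X$ lie over $y,y'$, define $W(\hat y,\hat y')\in\TT$ by requiring that $\hat y'$ be $W(\hat y,\hat y')$ times the parallel transport of $\hat y$ along a minimizing geodesic from $y$ to $y'$. This geodesic is unique for almost every $y'$. Set
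\[
\Gamma_j(\hat y,\hat y')=e^{-d(y,y')^2/2\theta_j}\,W(\hat y,\hat y'),
\]
with $d=\infty$ and $\Gamma_j=0$ between different components. A \emph{Gaussian triple} is one of the form
\[
h_j(x)=c_j\,\Gamma_j(\hat o_j,x\hat o_{j+1}),\qquad c_j\in\mathbb C\setminus\{0\},\quad \hat o_1,\hat o_2,\hat o_3\in\hat X.
\]
Since $\Delta=1$ on $K$, we may regard $\log\Delta$ as a function on $X$. A geometry, and any Gaussian triple built from it, is \emph{$\eps$-flat} if
\[
|\Rm|,\ |\nabla\Rm|,\ |\nabla^2\Rm|,\ |F|,\ |d\log\Delta|\ \le\ \eps,
\]
where $\Rm$ is the curvature tensor. It is \emph{$\eps$-diffuse} if, in addition, the scalar curvature satisfies $|\Scal|\le\eps^2$. Every geometry becomes $\eps$-diffuse when its metric is multiplied by a large constant. Finally, with $z^{\langle r\rangle}=|z|^{r-1}z$, we use the squared Hellinger distance
\[
\D(\ff,\hh)=\sum_j\big\|f_j^{\langle p_j/2\rangle}-h_j^{\langle p_j/2\rangle}\big\|_2^2\approx\sum_j\int|f_j-h_j|^2(|f_j|+|h_j|)^{p_j-2}.
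\]

\begin{theorem}\label{thm:main}
Let $n\ge0$ and let $\K\subset(1,\infty)^3$ be a compact set of admissible exponents. There is $C=C(n,\K)$ such that the following hold for every locally compact group $G$ with $n(G)=n$, every $\bp\in\K$, every normalized $\ff$ and every $\eps>0$.
\begin{enumerate}
\item[(i)] If $\delta(\ff)\le\eps^2$, then $\D(\ff,\hh)\le C\eps^2$ for some $C\eps$-diffuse Gaussian triple $\hh$.
\item[(ii)] If $\hh$ is an $\eps$-diffuse Gaussian triple, then $\delta(\ff)\le C(\eps^2+\D(\ff,\hh))$.
\end{enumerate}
\end{theorem}

The deficit is thus determined up to a constant factor:
\[
\delta(\ff)\approx_{n,\K}\inf\{\D(\ff,\hh)+\eps^2:\ \eps>0,\ \hh\text{ an $\eps$-diffuse Gaussian triple}\}.
\]
By H\"older's inequality, (i) gives, for $\eps\le1$,
\begin{equation}\label{eq:Lp}
\|f_j-h_j\|_{p_j}^{\max(2,p_j)}\le C\eps^2.
\end{equation}
These exponents are optimal on every group with $n\ge1$. The range of $\bp$ cannot be enlarged either: if $p_1=1$, one may take $f_1$ to be an approximate identity and $f_2$ arbitrary. On nilpotent groups the theorem has an explicit form in exponential coordinates (Theorem \ref{thm:nil}), which contains Theorem \ref{thm:oneill}.

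The proof in \cite{ONeill} starts from Christ's qualitative theorem. We use no earlier stability result. Section \ref{sec:prob} restates the problem in terms of probability measures. In Section \ref{sec:tower} we prove \eqref{eq:young} by transport, keeping track of the errors. From these we extract an approximate action of $G$ on $\R^n$ in Section \ref{sec:action}, and we correct it to a true action on a manifold in Section \ref{sec:straight}. Sections \ref{sec:curv} and \ref{sec:fun} contain an expansion in the manner of \cite{BE,ChristSY,ONeill}, and Section \ref{sec:end} finishes the proof. Nilpotent groups, maximizers and sharpness are treated in Section \ref{sec:var}.

\section{Translation Into Probability Measures}\label{sec:prob}

A continuous, compactly supported triple lives on a $\sigma$-compact open subgroup. By the Kakutani--Kodaira theorem, it factors through a second countable quotient of that subgroup by a compact normal subgroup. Passing to this quotient changes neither $n$ nor $\Phi$. A geometry for the quotient induces one for $G$ with the same bounds, and Gaussian triples pull back to Gaussian triples. By density, it therefore suffices to prove Theorem \ref{thm:main}(i) when $G$ is second countable and, after a further small perturbation, when the $f_j$ vanish nowhere.

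We will argue by contradiction. Through Section \ref{sec:straight}, we consider a \emph{sequence} of second countable groups $G$ with $n(G)=n$, exponents $\bp\in\K$, and normalized nowhere vanishing triples with
\[
\delta(\ff)\le\eps^2,\qquad 0<\eps\to0.
\]
The index is suppressed, so an ``element'' of $G$ usually means a sequence of elements. Implicit constants do not depend on the index, and finitely many indices may be ignored.

For probability measures $\nu$, we say $Z=O_P(\eps)$ \emph{under} $\nu$ if $\limsup\nu(|Z|>C\eps)\to0$ as $C\to\infty$. We write $\nu\asymp\nu'$ for mutual contiguity in the sense of Le Cam: $\nu(E)\to0$ if and only if $\nu'(E)\to0$. Equivalently, $\log(d\nu/d\nu')=O_P(1)$ under both measures. Such measures have the same $O_P$ estimates. Three elementary facts will be used often.
\begin{itemize}
\item An estimate valid for every sequence of values of a parameter is uniform in that parameter, as one sees by choosing a worst sequence.
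\item A finite quantity $Z(a,x)$ is $O_P(\eps)$ under $\nu(da)\nu^a(dx)$ if and only if, for each $\eta>0$, there are sets $E$ with $\nu(E)\ge1-\eta$ such that $Z(a,\cdot)=O_P(\eps)$ under $\nu^a$ for every sequence $a\in E$. To find $E$, choose $C_i$ so that $|Z|>C_i\eps$ has probability at most $\eta4^{-i}$, and keep those $a$ for which its conditional probability is at most $2^{-i}$ for all $i\ge1$. The converse is Fubini's theorem. We refer to choosing $a\in E$ as \emph{freezing} $a$.
\item If $d\nu/d\nu'\to1$ in probability under either measure, then $\nu-\nu'\to0$ in total variation.
\end{itemize}

Let $\mu_j$ be the probability measure with density $\rho_j=|f_j|^{p_j}$. The next three sections prove the following.

\begin{proposition}\label{prop:key}
Along a subsequence, there are $O(\eps)$-flat Gaussian triples $\hh$ such that $\D(\ff,\hh)\to0$ and $f_j/h_j=1+O_P(\eps)$ under $\mu_j$.
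\end{proposition}

On $\{x_1x_2x_3=e\}$, let $\nu_j$ be the law under which the two variables $x_i$, $i\ne j$, are independent with laws $\mu_i$. We use the coordinates $a=x_1$ and $b=x_3^{-1}$, and write $x=x_2=a^{-1}b$. Let $\mu$ be the image of $\mu_3$ under inversion; its density is $\rho(b)=\rho_3(b^{-1})\Delta(b^{-1})$. With respect to $da\,db$, the densities of $\nu_1,\nu_2,\nu_3$ are
\[
\rho_2(x)\Delta(x)\rho(b),\qquad\rho_1(a)\rho(b),\qquad\rho_1(a)\rho_2(x).
\]
Hence $I:=\T(|f_1|,|f_2|,|f_3|)$ is the mass of the measure $\nu_1^{\theta_1}\nu_2^{\theta_2}\nu_3^{\theta_3}$. In particular, $\T$ is invariant under cyclic permutation of the indices. Put $\pi=I^{-1}\nu_1^{\theta_1}\nu_2^{\theta_2}\nu_3^{\theta_3}$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\pi(E)\le I^{-1}\nu_j(E)^{\theta_j}.
\end{equation}

For the Euclidean model, let $\sigma_j=\theta_j(1-\theta_j)$, and let $\gamma_j$ be the centered Gaussian density of covariance $\sigma_j\,\mathrm{Id}$, in any dimension. On $\R^n\times\R^n$,
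\begin{equation}\label{eq:model}
\gamma_1(s)^{1-\theta_1}\gamma_2(u-s)^{1-\theta_2}\gamma_3(u)^{1-\theta_3}=\A^n\,\pi_0(s,u),
\end{equation}
where $\pi_0$ is the centered Gaussian probability density with marginals $\gamma_1,\gamma_3$ and cross-covariance $\theta_1\theta_3\,\mathrm{Id}$. Its correlation is $\varrho=\theta_1\theta_3/\sqrt{\sigma_1\sigma_3}\in(0,1)$. The Mehler kernel $M=\pi_0/(\gamma_1\otimes\gamma_3)$ satisfies
\begin{equation}\label{eq:mehler}
\log M(\sqrt{\sigma_1}\xi,\sqrt{\sigma_3}\zeta)=\mathrm{const}+\frac{\varrho\,Q_\varrho(\xi,\zeta)}{2(1-\varrho^2)},\qquad Q_\varrho(\xi,\zeta)=2\xi\cdot\zeta-\varrho|\xi|^2-\varrho|\zeta|^2.
\end{equation}

\section{Transport Along a Tower of Subgroups}\label{sec:tower}

A \emph{tower} is a chain of closed subgroups $G=S_0\supset S_1\supset\dots\supset S_m=\{e\}$ in which some steps are \emph{marked}. For a marked step we require that $S_i\backslash S_{i-1}$ be diffeomorphic to $\R$, with $S_{i-1}$ acting on it through a connected Lie group, and we fix an orientation of this line. Nothing is required of the other steps.

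At a marked step, right translation gives each fiber of $S_i\backslash G\to S_{i-1}\backslash G$ a well-defined orientation. Let $\lambda$ be a probability measure on $G$ with positive density. Its Knothe map $R_\lambda$ (compare \cite{Knothe}) has one coordinate for each marked step. At $b\in G$, this coordinate is obtained by evaluating the conditional distribution function of $S_ib$ given $S_{i-1}b$, and then applying the inverse of the standard normal distribution function. Thus $R_\lambda$ sends $\lambda$ to the standard Gaussian measure, and $R_{\lambda g}(bg)=R_\lambda(b)$. Here $\lambda g$ and $g\lambda$ denote the translates of $\lambda$. Define
\[
s(a)=\sqrt{\sigma_1}R_{\mu_1}(a),\qquad u(b)=\sqrt{\sigma_3}R_\mu(b),\qquad t^a(x)=\sqrt{\sigma_2}R_{a\mu_2}(ax).
\]

\begin{proposition}\label{prop:transport}
If $G$ has a tower with $n$ marked steps, then $I\le\A^n$. If the towers have bounded length and $I\ge(1-O(\eps^2))\A^n$, then under $\pi$,
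\begin{gather}
t^a(x)=u(b)-s(a)+O_P(\eps),\label{eq:t}\\
\frac{\rho_2(x)}{\rho(b)}=\frac{\gamma_2(u-s)}{\gamma_3(u)}(1+O_P(\eps)),\qquad
\frac{\rho_2(x)\Delta(x)}{\rho_1(a)}=\frac{\gamma_2(u-s)}{\gamma_1(s)}(1+O_P(\eps)).\label{eq:ratios}
\end{gather}
Moreover, $d\pi/d\nu_2=M(s,u)(1+O_P(\eps))$ and $\pi\asymp\nu_1\asymp\nu_2\asymp\nu_3$.
\end{proposition}

The inequality is that of \cite{WY}; what we need is the information about near equality. The proof combines slicing along a closed subgroup, as in \cite{Satomi}, with a version for monotone kernels of Barthe's argument on $\R$ \cite{Barthe}. We first check that suitable towers exist.

\begin{lemma}
$G$ has a tower of length at most $2n+1$ with exactly $n=n(G)$ marked steps.
\end{lemma}

\begin{proof}
We claim that a nontrivial connected Lie group $L$ acts transitively either on a circle or on a closed manifold of positive dimension with finite fundamental group. If $L$ is solvable, it maps onto $\TT$. Otherwise, passing to a quotient, we may assume $L$ is simple with trivial center. If $L$ is compact, use $L$ itself. If it has real rank one, use the boundary sphere of its symmetric space.

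In higher rank, let $K$ be a maximal compact subgroup. Its Lie algebra $\mathfrak k$ is spanned by the centralizer in $\mathfrak k$ of a Cartan subspace and by the spaces $\mathfrak k\cap(\mathfrak l_\alpha+\mathfrak l_{-\alpha})$, with $\alpha$ a restricted root. Each of these centralizes a nonzero element of the Cartan subspace, so it lies in a proper parabolic subalgebra. Since $[\mathfrak k,\mathfrak k]$ has codimension at most one in $\mathfrak k$, some proper parabolic subgroup $P$ satisfies $[\mathfrak k,\mathfrak k]+(\mathfrak k\cap\mathfrak p)=\mathfrak k$. The compact semisimple group $[K,K]$ then acts transitively on $L/P$, and the claim follows.

Let $S$ be the identity component of a stabilizer. Then $L/S$ covers the manifold, so it is compact or a line. It is homotopy equivalent to $K_L/K_S$, where $K_S\subset K_L$ are maximal compact subgroups of $S$ and $L$. Comparing dimensions, $n(S)=n(L)$ in the compact case and $n(S)=n(L)-1$ in the other. Induction on $\dim L$ gives a tower of $L$ with $n(L)$ marked steps. Pull it back to $G$, add an unmarked step at each end, and merge consecutive unmarked steps.
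\end{proof}

\begin{lemma}\label{lem:knothe}
If $\lambda,\lambda'$ have positive densities $k,k'$ with $\|\sqrt k-\sqrt{k'}\|_2=O(\eps)$, then $k'/k=1+O_P(\eps)$ and $R_{\lambda'}=R_\lambda+O_P(\eps)$ under $\lambda$.
\end{lemma}

\begin{proof}
The first claim is Chebyshev's inequality. The total variation distance of $\lambda$ and $\lambda'$ is $O(\eps)$, and hence so is the $\lambda$-mean total variation distance of their conditional laws at each step. The conditional distribution functions therefore differ by $O_P(\eps)$. Since $R_\lambda=O_P(1)$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transport}]
We prove the inequality, \eqref{eq:t} and \eqref{eq:ratios} by induction on the length. Length zero is trivial.

\emph{Slicing.} Let $S=S_1$ and $Y=S\backslash G$, and choose a Borel section $y\mapsto\tilde y$. Write $a=a'\tilde y$ and $b=b'\tilde z$ with $a',b'\in S$, and put $x'=a'^{-1}b'$, so that $x=\tilde y^{-1}x'\tilde z$. Haar measure on $G$ is the product of left Haar measure on $S$ and a measure on $Y$. Factor
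\begin{gather*}
\rho_1(a)=\bar\rho_1(y)\rho_1^y(a'),\qquad\rho(b)=\bar\rho(z)\rho^z(b'),\\
\rho_2(x)=P(y,z)k(x'),\qquad\rho_2(x)\Delta(x)=P'(y,z)k'(x')\Delta_S(x'),
\end{gather*}
where $\rho_1^y,\rho^z,k,k'$ are probability densities on $S$, the last two depending on $(y,z)$. If $x$ has law $\mu_2$, then $P(y,\cdot)$ is the density of $yx$ and $P'(\cdot,z)$ is the density of $zx^{-1}$.

Write $k^{\theta_3}k'^{\theta_1}=(\kappa\bar k)^{1-\theta_2}$, with $\bar k$ a probability density and $\kappa$ a constant. The arithmetic-geometric mean inequality gives $1-\kappa\ge c\|\sqrt k-\sqrt{k'}\|_2^2$. As $\kappa\bar k$ lies between $k$ and $k'$,
\begin{equation}\label{eq:kappa}
\|\sqrt k-\sqrt{\bar k}\|_2^2+\|\sqrt{k'}-\sqrt{\bar k}\|_2^2\le C(1-\kappa).
\end{equation}
Let $I_S(y,z)$ and $\pi_S$ be the analogues of $I$ and $\pi$ for the densities $\rho_1^y,\bar k,\rho^z$ on $S$. Then $\pi_S$ is the conditional law of $(a',b')$ under $\pi$, and the density of $(y,z)$ is
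\begin{equation}\label{eq:marginal}
I^{-1}H\kappa^{1-\theta_2}I_S,\qquad H=(P'\bar\rho)^{\theta_1}(\bar\rho_1\bar\rho)^{\theta_2}(\bar\rho_1P)^{\theta_3}.
\end{equation}

\emph{An unmarked first step.} Put $\alpha=P'/\bar\rho_1$, $\beta=P/\bar\rho$ and $J=\theta_1\alpha+\theta_2+\theta_3\beta$. Then
\[
H=\frac{\alpha^{\theta_1}\beta^{\theta_3}}J\,\Omega,\qquad\Omega=J\bar\rho_1\bar\rho,\qquad\iint\Omega=1.
\]

\emph{A marked first step.} For the moment, let $s,t,u$ denote only the first coordinates of $s(a),t^a(x),u(b)$. We use $s$ and $u$ as coordinates on the two copies of $Y$, and take densities with respect to $ds$ and $du$; thus $\bar\rho_1=\gamma_1$ and $\bar\rho=\gamma_3$. Because $G$ preserves the order of $Y$,
\[
\int_{-\infty}^t\gamma_2=\mu_2\{x:yx\le z\}=\mu_2\{x:y\le zx^{-1}\}.
\]
So $t(s,u)$ is decreasing in $s$, increasing in $u$, and locally absolutely continuous in each variable. It is therefore continuous and in $W^{1,1}_{\rm loc}$. With $\alpha=-\partial_st$ and $\beta=\partial_ut$, we have $P'=\gamma_2(t)\alpha$ and $P=\gamma_2(t)\beta$. Set
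\[
r=s+t-u,\qquad\Theta(s,u)=(s,u)+r\,(-\theta_1,\theta_3).
\]
The map $\Theta$ preserves each line of direction $(-\theta_1,\theta_3)$. It is increasing on each such line, with derivative $J=\theta_1\alpha+\theta_2+\theta_3\beta$ almost everywhere. Hence $\Theta$ pushes $\Omega=(\pi_0\circ\Theta)J$ forward to a measure at most $\pi_0$, and $\iint\Omega\le1$. For $v=(s,t,-u)$ we have $\sum_jv_j^2/\theta_j=r^2+\sum_j(v_j-\theta_jr)^2/\theta_j$. By \eqref{eq:model},
\[
H=\A\,e^{-r^2/2}\,\frac{\alpha^{\theta_1}\beta^{\theta_3}}J\,\Omega.
\]

\emph{The induction.} Let $n'$ be the number of marked steps in the tower of $S$. In both cases, \eqref{eq:marginal} equals $I^{-1}\A^nw\,\Omega$, where $w$ is the product of
\[
\alpha^{\theta_1}\beta^{\theta_3}/J,\qquad\kappa^{1-\theta_2},\qquad I_S/\A^{n'},\qquad\text{and, in the marked case, }e^{-r^2/2}.
\]
All these factors lie in $[0,1]$, so $I\le\A^n$. Under the hypothesis of near equality,
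\[
\int(1-w)\,d\pi\le I^{-1}\A^n\iint(1-w)\Omega\le I^{-1}\A^n-1=O(\eps^2),
\]
so each factor is $1-O_P(\eps^2)$. In particular $\alpha,\beta=1+O_P(\eps)$. In the marked case, we also have $r=O_P(\eps)$ and $\Theta=O_P(1)$, so $s,u=O_P(1)$ and $\gamma_2(t)=\gamma_2(u-s)(1+O_P(\eps))$. This accounts for the first coordinate of \eqref{eq:t}, if the step is marked, and for the factors $P/\bar\rho$ and $P'/\bar\rho_1$ in \eqref{eq:ratios}.

Now fix any sequence $(y,z)$ for which $1-w=O(\eps^2)$. The inductive hypothesis applies to $\rho_1^y,\bar k,\rho^z$. It gives the remaining coordinates and factors under $\pi_S$, with $\bar k$ in place of $k$ and $k'$. By \eqref{eq:kappa} and Lemma \ref{lem:knothe}, applied to left translates by $a'$, restoring $k$ and $k'$ costs $O_P(\eps)$ under $\rho_1^y(a')\bar k(x')\,da'db'$. By \eqref{eq:holder} it costs the same under $\pi_S$. This completes the induction.

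\emph{Contiguity.} The left sides of \eqref{eq:ratios} are $d\nu_3/d\nu_2$ and $d\nu_1/d\nu_2$, so the formula for $d\pi/d\nu_2$ follows from \eqref{eq:model}. Under $\nu_2$, the pair $(s,u)$ has law $\gamma_1\otimes\gamma_3$. Thus
\[
M(s,u)\,\nu_2,\qquad\frac{\gamma_2(u-s)}{\gamma_3(u)}\,\nu_2,\qquad\frac{\gamma_2(u-s)}{\gamma_1(s)}\,\nu_2
\]
are probability measures, each mutually contiguous with $\nu_2$. The first differs from $\pi$ by $o(1)$ in total variation. So \eqref{eq:ratios} holds under all three, and the last two differ by $o(1)$ from $\nu_3$ and $\nu_1$.
\end{proof}

\section{An Approximate Action on Euclidean Space}\label{sec:action}

The group $\EE=\mathrm{Isom}(\R^n)\times\TT$ acts on $\MM=\R^n\times\TT$. It preserves the flat kernels
\[
\Gamma_j((v,\zeta),(v',\zeta'))=e^{-|v-v'|^2/2\theta_j}\zeta'/\zeta.
\]
Let $m_0=(0,1)\in\MM$. We write $Z\doteq Z'$ if $Z/Z'$ equals a nonzero constant, which may depend on the index, times $1+O_P(\eps)$. Set
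\[
\varphi(g)=\int\sqrt{\rho(b)\rho(gb)}\,db,
\]
and call a sequence $g$ \emph{tame} if $\liminf\varphi(g)>0$.

\begin{proposition}\label{prop:action}
After a translation of $\ff$, we have $\mu_1\asymp\mu_2\asymp\mu$, and there is a Borel map $g\mapsto[g]$ from $G$ to $\EE$ with the following properties. Write $[g]m_0=(c(g),\omega(g))$.
\begin{enumerate}
\item[(a)] The tame sequences form a group. If $g,g'$ are tame, then $[g]$ is bounded, $g\mu\asymp\mu$, and
\[
[gg']=[g][g']+O(\eps),\qquad\Delta(g)=1+O(\eps),\qquad\varphi(g)=e^{-|c(g)|^2/8\sigma_3}+o(1).
\]
\item[(b)] Every open ball in $\R^n$ contains $c(g)$ for some tame $g$.
\item[(c)] There are bounded $m_1,m_2,m_3\in\MM$ such that, under $\mu_j$, we have $1/\varphi(x)=O_P(1)$ and $f_j(x)\doteq\Gamma_j(m_j,[x]m_{j+1})$.
\end{enumerate}
\end{proposition}

The main point is that $t^a$ depends on $a$ essentially through a rotation. Put $t=t^e$.

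\begin{lemma}\label{lem:rotation}
There is a Borel map $a\mapsto O_a\in O(n)$ such that $t^a=O_at+O_P(\eps)$ under $\mu_2$, uniformly in $a$.
\end{lemma}

\begin{proof}
Fix a sequence $a$. By right equivariance, $\xi=t/\sqrt{\sigma_2}$ and $\xi'=t^a/\sqrt{\sigma_2}$ are the Knothe maps of $\mu_2$ for the towers $(S_i)$ and $(a^{-1}S_ia)$. Apply Proposition \ref{prop:transport} to $(f_2,f_3,f_1)$ with each of these towers. We obtain two expressions for the same function $d\pi/d\nu_3$. By \eqref{eq:mehler}, now with $\varrho=\theta_1\theta_2/\sqrt{\sigma_1\sigma_2}$,
\[
Q_\varrho(\xi'(x_2),\zeta'(x_1))=Q_\varrho(\xi(x_2),\zeta(x_1))+O_P(\eps)\quad\text{under }\mu_1\otimes\mu_2,
\]
where $\zeta$ and $\zeta'$ are standard Gaussian under $\mu_1$.

Freeze $x_1$ at $n+1$ points where $\zeta$ is bounded and $\zeta'$ is close to the vertices of a fixed simplex. Subtracting the resulting relations gives $\xi'=L\xi+v+O_P(\eps)$, with $L$ a bounded matrix and $v$ a bounded vector. In the same way, $\zeta'=L'\zeta+v'+O_P(\eps)$. The quadratic polynomial $Q_\varrho(L\xi+v,L'\zeta+v')-Q_\varrho(\xi,\zeta)$ is then $O_P(\eps)$ under the standard Gaussian measure, so its coefficients are $O(\eps)$. The quadratic terms show that $L$ and $L'$ are orthogonal up to $O(\eps)$. The linear terms give $v'-\varrho v=O(\eps)$ and $v-\varrho v'=O(\eps)$, so $v=O(\eps)$. Hence $t^a=Ot+O_P(\eps)$ for some orthogonal $O$.

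For a Borel choice, let $O_a$ be the first member of a dense sequence in $O(n)$ that minimizes the median of $|t^a-O_at|$ to within $\eps$. Then $(O_a-O)t=O(\eps)$ with probability at least $1/3$. Since $t$ is Gaussian, $O_a=O+O(\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:action}]
By \eqref{eq:t} and the lemma, $u(b)-s(a)=O_at(x)+O_P(\eps)$ under $\pi$ and under each $\nu_j$. So we may replace $\gamma_2(u-s)$ by $\gamma_2(t(x))$ in \eqref{eq:ratios}. The first relation there then compares a function of $x$ with a function of $b$, and these variables are independent under $\nu_1$. The second compares a function of $x$ with a function of $a$, and these are independent under $\nu_3$. Freezing one variable gives
\[
\rho_1\doteq\gamma_1(s),\qquad\rho_2\doteq\gamma_2(t)\doteq\rho_2\Delta,\qquad\rho\doteq\gamma_3(u).
\]
Thus $\Delta\doteq1$ under $\mu_2$ and, by cyclic symmetry, under every $\mu_j$.

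We may assume $\T(\ff)>0$. Then $\int(1-\operatorname{Re}\prod_j\sgn f_j(x_j))\,d\pi\le\eps^2$, so $\prod_j\sgn f_j(x_j)=1+O_P(\eps)$. Define $\hat t,\hat u:G\to\MM$ and $\alpha:G\to\EE$ by
\begin{gather*}
\hat t(x)=(t(x),\sgn f_2(x)),\qquad\hat u(b)=(u(b),\overline{\sgn f_3(b^{-1})}),\\
\alpha(a)(v,\zeta)=(s(a)+O_av,\ \zeta\sgn f_1(a)).
\end{gather*}
We have shown that
\begin{gather}
\hat u(ax)=\alpha(a)\hat t(x)+O_P(\eps),\label{eq:pexider}\\
f_1(a)\doteq\Gamma_1(m_0,\alpha(a)m_0),\qquad f_2(x)\doteq\Gamma_2(m_0,\hat t(x)),\qquad f_3(b^{-1})\doteq\Gamma_3(\hat u(b),m_0).\label{eq:fform}
\end{gather}

Call a sequence $a$ \emph{good} if $\alpha(a)$ is bounded, $a\mu_2\asymp\mu$, and \eqref{eq:pexider} holds for this $a$ under $\mu_2$. Freeze $a$ in \eqref{eq:pexider} and in $\log(d\nu_3/d\nu_2)=O_P(1)$. For each $\eta>0$, this gives sets $E$ with $\mu_1(E)\ge1-\eta$ in which every sequence is good. Choose a good $a_0$. Similarly, using $\nu_1\asymp\nu_3$, choose $x_0$ such that $\hat t(x_0)$ is bounded, $\mu_1x_0\asymp\mu$, and \eqref{eq:pexider} holds for $x=x_0$ under $\mu_1$. With $b_0=a_0x_0$, apply the translation
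\[
(a,x,b)\mapsto(aa_0^{-1},\ a_0xb_0^{-1},\ bb_0^{-1}),
\]
carrying along the measures and the maps $\alpha,\hat t,\hat u$. This reduces us to $a_0=x_0=e$. In particular, $\mu_1\asymp\mu_2\asymp\mu$.

Let $\mathcal G$ be the set of sequences $g$ such that $g\mu\asymp\mu$ and, for some bounded $[g]\in\EE$,
\[
\hat u(gb)=[g]\hat u(b)+O_P(\eps)\quad\text{under }\mu.
\]
Since $u$ is Gaussian, $[g]$ is determined up to $O(\eps)$. Minimizing medians as in Lemma \ref{lem:rotation}, we obtain a Borel map on all of $G$ which is a valid choice for every $g\in\mathcal G$. It follows from the definition that $\mathcal G$ is a group, on which $[gg']=[g][g']+O(\eps)$. Every good $a$ belongs to $\mathcal G$, with
\begin{equation}\label{eq:good}
[a]=\alpha(a)\alpha(e)^{-1}+O(\eps).
\end{equation}

Let $g\in\mathcal G$. The relations $\Delta\doteq1$ and $\rho\doteq\gamma_3(u)$ hold at both $b$ and $gb$. Therefore $\Delta(g)=1+O(\eps)$, and $\sqrt{\rho(gb)/\rho(b)}-\sqrt{\gamma_3([g]u)/\gamma_3(u)}\to0$ in probability. Both square roots have norm 1 in $L^2(\mu)$, so we may take expectations, which gives the formula for $\varphi(g)$. In particular $g$ is tame.

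Conversely, let $g$ be tame. If $E\cap g^{-1}E$ is empty, then $\varphi(g)\le2\mu(G\setminus E)^{1/2}$, which is false for small $\eta$. Hence $g=a'a^{-1}$ with $a,a'$ good, and $g\in\mathcal G$. This proves (a).

For (b), take $g=a'a^{-1}$, where $a,a'$ are good, $s(a)$ is close to $0$, and $s(a')$ is close to the center of the ball.

The first claim in (c) holds because good sequences are tame and $\varphi(g^{-1})=\varphi(g)$. Put $m_1=m_0$, $m_2=\alpha(e)m_0$ and $m_3=\alpha(e)\hat t(e)$. Use \eqref{eq:good}, and then \eqref{eq:pexider} at $x=e$ and at $a=e$. Up to $O_P(\eps)$,
\[
\alpha(a)m_0=[a]m_2,\qquad\hat u(b)=[b]m_3,\qquad\alpha(e)\hat t(x)=[x]m_3.
\]
Substitute these in \eqref{eq:fform} and use the invariance of $\Gamma_j$.
\end{proof}

\section{Straightening Lemma}\label{sec:straight}

We now replace the approximate action on $\MM$ by a true action on a nearby manifold. The manifold is cut out by an average of squared distance functions, an idea of Fefferman, Mitter and Narayanan \cite{FMN} which we carry out equivariantly in $L^2(G)$.

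\begin{lemma}[Straightening Lemma]\label{lem:straight}
Along a subsequence, there are an $O(\eps)$-flat geometry and a point $\hat o\in\hat X$, lying over $o\in X$, with the following properties. A sequence $g$ is tame if and only if $d(o,go)=O(1)$, and in that case
\[
d(o,go)=|c(g)|+O(\eps),\qquad W(\hat o,g\hat o)=\omega(g)+O(\eps).
\]
Every bounded sequence in $\R^n$ equals $c(g)+O(\eps)$ for some tame $g$.
\end{lemma}

\begin{proof}
Estimates for smooth maps are meant in $C^l$ for every fixed $l$.

\emph{Step 1: an almost equivariant embedding.} Let $U=\{\varphi>e^{-100/8\sigma_3}\}$. This set is open and relatively compact, since $\varphi$ is a matrix coefficient of the regular representation. Every sequence in $U$ is tame, and a tame sequence with $|c(g)|\le9$ eventually lies in $U$. Scale Haar measure so that $|U|=1$. Along a subsequence, its image under $c:U\to\R^n$ converges weakly to a measure $\mathfrak m$.

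The support of $\mathfrak m$ contains $\{|v|\le8\}$. Indeed, fix a small $r>0$ and let $U_r=\{g\in U:|c(g)|<r\}$. Since $|c(g^{-1}g')|=|c(g)-c(g')|+O(\eps)$ for $g,g'\in U$, boundedly many left translates of $U_r$ cover $U$. So $|U_r|$ is bounded below, and Proposition \ref{prop:action}(b) lets us translate $U_r$ to lie near any given $v$.

The group $\hat G=G\times\TT$ acts on $\mathcal H=L^2(G;\mathbb C)$ by left translation and scalar multiplication. We regard $\mathcal H$ as a real Hilbert space, and extend $[\cdot]$, $c$, $\omega$ and tameness to $\hat G$ in the obvious way. Fix a smooth radial $\chi\ge0$, supported in the unit ball of $\R^n$, with $\chi(0)=1$. Put $\hat\chi(v,\zeta)=\zeta\chi(v)$, and define $\Psi:\MM\to\mathcal H$ by
\[
\Psi(m)(g)=\mathbf 1_U(g)\,\hat\chi([g]^{-1}m).
\]
The derivatives of $\Psi$ are bounded. The functions $\langle\Psi(m),\Psi(m')\rangle$ converge smoothly to the corresponding functions for the map $(v,\zeta)\mapsto\zeta\chi(\cdot-v)\in L^2(\mathfrak m)$, which is an embedding on $\{|v|\le6\}$. Hence $\Psi$ is uniformly bi-Lipschitz there. If $\hat g$ is tame and $|c(\hat g)|\le3$, then
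\begin{equation}\label{eq:equiv}
\hat g\,\Psi(m)=\Psi([\hat g]m)+O(\eps)\qquad\text{for }m=(v,\zeta),\ |v|\le2.
\end{equation}
Indeed, wherever either side is nonzero, both indicator functions equal 1. The difference is therefore supported in $U$, and it is pointwise $O(\eps)$ by Proposition \ref{prop:action}(a).

\emph{Step 2: averaging.} Let $\psi=\Psi(m_0)$, and let $\B_r\subset\mathcal H$ be the ball of radius $r$ about $\psi$. For a small fixed $\tau$, each $z\in\B_{5\tau}$ has a unique nearest point $\Psi(q(z))$ on $\Psi(\{|v|\le2\})$, and $q$ has bounded derivatives.

Suppose $z$ and $\hat gz$ both lie in $\B_{5\tau}$. Then $\psi$ and $\hat g\psi$ are nonzero at a common point, so $\hat g$ is tame and $|c(\hat g)|\le2+o(1)$. By \eqref{eq:equiv} and the implicit function theorem, $q(\hat gz)=[\hat g]q(z)+O(\eps)$. Writing $\zeta=e^{i\vartheta}$, we conclude that each of the tensor fields
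\[
D(z)=\tfrac12\|z-\Psi(q(z))\|^2,\qquad q^*|dv|^2,\qquad q^*d\vartheta
\]
satisfies $\hat g^*\Xi=\Xi+O(\eps)$ where both sides are defined.

Take a smooth $w\ge0$, equal to 1 on $\B_{2\tau}$ and supported in $\B_{3\tau}$. Using right Haar measure on $\hat G$, set
\[
\overline\Xi=\int\hat g^*(w\,\Xi)\,d\hat g\Big/\int\hat g^*w\,d\hat g.
\]
This field is smooth and exactly invariant on $\hat G\B_\tau$. Let $V_r=\{\hat g:\hat g\psi\in\B_r\}$. For $z\in\B_\tau$, the weight $w(\hat gz)$ equals 1 on $V_\tau$ and vanishes off $V_{4\tau}$. By \eqref{eq:equiv}, the set $V_{4\tau}\psi$ has a $\tau$-net of bounded size, so boundedly many left translates of $V_\tau$ cover $V_{4\tau}$. Both sets are symmetric, so their right Haar measures equal their left Haar measures and are comparable. It follows that $\overline\Xi=\Xi+O(\eps)$ on $\B_\tau$.

\emph{Step 3: an invariant manifold.} The Hessian of $D$ at $\psi$ is the orthogonal projection $\Pi$ onto the normal space of $\Psi$. So for a small fixed $\tau'$ and $z\in\hat G\B_{\tau'}$, the Hessian of $\overline D$ at $z$ has spectrum close to $\{0,1\}$. Let $\Pi_z$ be the spectral projection for the part near 1. It is given by a contour integral, so it depends smoothly on the Hessian. The set
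\[
Z=\{z\in\hat G\B_{\tau'}:\Pi_z\nabla\overline D(z)=0\}
\]
is $\hat G$-invariant. On $\B_{\tau'}$, where $\Pi_z$ is close to $\Pi$, its equation is equivalent to $\Pi\,\Pi_z\nabla\overline D(z)=0$. The left side is an $O(\eps)$ perturbation of the corresponding map for $D$. That map vanishes on the image of $\Psi$ and has derivative $\Pi$ at $\psi$.

By the implicit function theorem, $Z$ is a smooth manifold of dimension $n+1$. In a fixed neighborhood of $\psi$ it is a graph $O(\eps)$-close to the image of $\Psi$. Inverting $q|_Z$, which commutes locally with $\TT$, gives a $\TT$-equivariant chart
\[
\iota:\{|v|<r_0\}\times\TT\to Z,\qquad\iota=\Psi+O(\eps),
\]
with $r_0$ small and fixed. Let $\hat o=\iota(m_0)$, and let $Z_0$ be its component in $Z$.

The group $\hat G$ acts properly and isometrically on $\mathcal H\setminus\{0\}$. The subgroup of $G$ preserving $Z_0$ is open, and it acts properly and isometrically on the $n$-manifold $X_0=Z_0/\TT$. By the Myers--Steenrod theorem, it acts through a Lie group $L$, with compact kernel. Thus $n(L)=n$. The stabilizers are compact, so every orbit has dimension at least $n$ and is open. Hence the action is transitive, the stabilizers in the identity component of $L$ are maximal compact, and $X_0$ is diffeomorphic to $\R^n$. Put $\hat X=\hat GZ_0$ and $X=\hat X/\TT$.

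The vector field $iz$ generates the action of $\TT$. It is annihilated by $q^*|dv|^2$ and is given the value 1 by $q^*d\vartheta$, and averaging preserves both properties. So $\overline{q^*|dv|^2}$ defines an invariant metric on $X$, and $\overline{q^*d\vartheta}$ an invariant connection. This is our geometry. In the chart $\iota$, these tensors are $|dv|^2+O(\eps)$ and $d\vartheta+O(\eps)$. Hence $F$, $\Rm$ and the derivatives of $\Rm$ are $O(\eps)$.

\emph{Step 4: comparison of the two actions.} By \eqref{eq:equiv}, if $\hat g\hat o=\iota(m)$, then $\hat g$ is tame and $[\hat g]m_0=m+O(\eps)$. Conversely, if $\hat g$ is tame and $c(\hat g)\to0$, then $\hat g\hat o$ lies in the chart.

Suppose $l=d(o,go)$ is bounded, and let $\hat g=(g,W(\hat o,g\hat o)^{-1})$. Then $\hat g\hat o$ is the endpoint of the horizontal lift of a geodesic of length $l$. Cut it into $N=O(1)$ pieces of length $l/N<r_0/4$. This gives $\hat g=\hat g_1\cdots\hat g_N$, where each $\hat g_i\hat o$ is the endpoint of a horizontal geodesic of length $l/N$ from $\hat o$. So $[\hat g_i]m_0=(v_i,1)+O(\eps)$ with $|v_i|=l/N$. Therefore $g$ is tame, $\omega(g)=W(\hat o,g\hat o)+O(\eps)$, and $|c(g)|\le l+O(\eps)$.

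Next, let $v$ be bounded, and choose $N=O(1)$ with $|v|/N<r_0/4$. We define $g_1,\dots,g_N$ successively, so that $g_io$ has coordinate $[g_1\cdots g_{i-1}]^{-1}(iv/N)$ in the chart. By induction, this coordinate has length $|v|/N+O(\eps)$, and $c(g_1\cdots g_i)=iv/N+O(\eps)$. The product $g'=g_1\cdots g_N$ is tame, with $c(g')=v+O(\eps)$ and $d(o,g'o)\le|v|+O(\eps)$. If $v=c(g)$ with $g$ tame, then $c(g'^{-1}g)=O(\eps)$, and so $d(g'o,go)=O(\eps)$. Hence $d(o,go)\le|c(g)|+O(\eps)$.

It remains to bound $d\log\Delta$. We now know that $\log\Delta=O(\eps)$ on bounded balls about $o$. Because $\log\Delta$ is a homomorphism, its average against a radial bump centered at $y$ equals $\log\Delta(y)$ plus a constant. Differentiating the bump at $y=o$ gives $|d\log\Delta|=O(\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Translations preserve the class of Gaussian triples of each geometry, so we may work with the translated $\ff$. Choose tame $g_j$ with $c(g_j)$ equal, up to $O(\eps)$, to the first component of $m_j$. Let $h_j(x)$ be $\Gamma_j(g_j\hat o,xg_{j+1}\hat o)$, normalized. Apply the Straightening Lemma to $g_j^{-1}xg_{j+1}$ and use Proposition \ref{prop:action}(c). For some constants $c_j$,
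\begin{equation}\label{eq:cj}
f_j=c_jh_j(1+O_P(\eps))\quad\text{under }\mu_j.
\end{equation}

Let $\lambda$ be the probability measure proportional to $e^{-d(o,go)^2}dg$. By Bishop--Gromov volume comparison, $d(o,go)=O_P(1)$ under $\lambda$ and under $|h_j|^{p_j}dg$. Comparing densities, $\lambda$ is mutually contiguous with $|h_j|^{p_j}dg$, with its own image under inversion, and with $\lambda b$ for tame $b$. Since also $g\mu\asymp\mu$ for tame $g$,
\[
\mu\asymp\int g\mu\,d\lambda(g)=\int\lambda b\,d\mu(b)\asymp\lambda.
\]
So \eqref{eq:cj} holds under both $|f_j|^{p_j}dx$ and $|h_j|^{p_j}dx$. As these are probability measures, $|c_j|\to1$ and $\|f_j-c_jh_j\|_{p_j}\to0$. The triple $(c_jh_j)$ has the required properties.
\end{proof}

\section{Expansion in Curvature}\label{sec:curv}

In this section and the next, $\hh$ is any $\eps$-flat Gaussian triple, $\eps>0$ is small, and constants depend only on $n$ and $\K$. The following plays the role of the expansions in the group structure and the twisting factor in \cite{ONeill}.

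\begin{proposition}\label{prop:curv}
$\log(\Phi(\hh)/\A^n)=\frac12\theta_1\theta_2\theta_3\Scal+O(\eps^2)$.
\end{proposition}

After translating and scaling, we may assume $\hat o_j=\hat o$, $c_j>0$ and $\|h_j\|_{p_j}=1$, and that Haar measure projects to Riemannian volume. Write $|x|=d(o,xo)$, $\lambda_j=|h_j|^{p_j}dx$ and $\Lambda=\log(1/\eps)$. A quantity is $O^*(\eps^l)$ if it is bounded by $C\eps^l(1+|v|+|w|)^C$.

\begin{lemma}\label{lem:normal}
Normal coordinates at $o$ exist for $|v|\le10\Lambda$. In them the metric is $\mathrm{Id}+B_v$, where $|B_v|\le C\eps|v|^2$ and the first two derivatives of $B$ are $O^*(\eps)$. If $n\le1$, then $B=0$. If $n\ge2$, the average $\bar B$ of $B$ under $O(n)$ satisfies
\[
\bar B_v(\xi,\xi)=-\frac{\Scal}{3n(n-1)}|v\wedge\xi|^2+O^*(\eps^2)|\xi|^2.
\]
\end{lemma}

\begin{proof}
A component of $X$ is homogeneous and contractible, hence uniformly contractible. Its filling radius is therefore infinite \cite[\S4.5]{Gromov}. By Guth's theorem \cite{Guth}, a complete $n$-manifold with filling radius at least $r$ contains an $r$-ball of volume at least $c(n)r^n$. By Cheeger, Gromov and Taylor \cite{CGT}, such a volume bound together with $|\Rm|\le r^{-2}$ gives injectivity radius at least $c'(n)r$ at the center. Take $r=\eps^{-1/2}$ and use homogeneity. The bounds on $B$ follow from the Jacobi equation and its first two derivatives in $v$.

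By the Gauss lemma, $\bar B_v(\xi,\xi)=k(|v|)|v\wedge\xi|^2/|v|^2$ with $k(r)=O(r^2)$. The linearized scalar curvature $\sum_{i,l}(\partial_i\partial_lB_{il}-\partial_i^2B_{ll})$ equals $\Scal+O^*(\eps^2)$. Since $\Scal$ is constant, the same is true for $\bar B$. That is,
\[
-(n-1)\,r^{1-n}\big(r^{n-2}(rk)'\big)'=\Scal+O^*(\eps^2).
\]
Integrating twice gives the formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curv}]
Volumes of balls grow at most exponentially, so
\begin{equation}\label{eq:tail}
\|h_j\mathbf 1_{|x|>\Lambda}\|_{p_j}=O(\eps^{10}).
\end{equation}
By \eqref{eq:young}, we may restrict the integral $\T(\hh)$ to $|x_1|,|x_3|\le2\Lambda$. Let $v,w$ be the normal coordinates of $x_1o$ and $x_3^{-1}o$. Then $|x_1|=|v|$ and $|x_3|=|w|$. The volume element is $1+\frac12\tr B+O^*(\eps^2)$. Because geodesics are critical for the energy,
\[
|x_2|^2=|w-v|^2+\int_0^1B_{v+r(w-v)}(w-v,w-v)\,dr+O^*(\eps^2).
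\]
The product of the three factors $W$ is the holonomy of a geodesic triangle. By Stokes' theorem it equals $e^{i\vartheta}$, with $\vartheta=O^*(\eps)$ real. With $\beta=\log\Delta=O^*(\eps)$, the modular factor is $e^{-\theta_1\beta(v)-\theta_2\beta(w)}$.

We expand about the model \eqref{eq:model}. The first-order term in $\vartheta$ is purely imaginary, so it changes $|\T(\hh)|$ by $O(\eps^2)$. For the term in $\beta$, the substitution $x\mapsto x^{-1}$ gives $\int\gamma_j(|x|)\beta\,dx=-\int\gamma_j(|x|)\beta e^{-\beta}dx$. Hence the mean of $\beta$ under $\gamma_j$ is $O(\eps^2)$. Up to $O(\eps^2)$, then, $\log(\Phi(\hh)/\A^n)$ equals
\[
\frac12\iint\Big(\tr B_v+\tr B_w-\frac1{\theta_2}\int_0^1B_{v+r(w-v)}(w-v,w-v)\,dr\Big)\pi_0-\sum_j\frac{1-\theta_j}2\int\tr B\,\gamma_j,
\]
with the integrals truncated at radius $2\Lambda$. The last sum comes from the norms.

This functional is linear and $O(n)$-invariant, so we may replace $B$ by $\bar B$. By Lemma \ref{lem:normal} and the identity $\iint|v\wedge w|^2\pi_0=n(n-1)\theta_1\theta_2\theta_3$, its value up to $O(\eps^2)$ is
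\[
\frac{\Scal}6\Big(\theta_1\theta_3-\sigma_1-\sigma_3+\sum_j(1-\theta_j)\sigma_j\Big)=\frac12\theta_1\theta_2\theta_3\Scal.\qedhere
\]
\end{proof}

We record a cruder form of this expansion. On $\{|x_1|,|x_3|\le2\Lambda\}$, the complex measure $\Sigma$ whose integral defines $\T(\hh)$ satisfies
\begin{equation}\label{eq:crude}
d\Sigma=\A^nM(v,w)(1+O^*(\eps))\,d\lambda_1(x_1)\,d\lambda_3(x_3).
\end{equation}
In this range, the densities of $v$ under $\lambda_1$ and of $w$ under $\lambda_3$ are $\gamma_1(1+O^*(\eps))$ and $\gamma_3(1+O^*(\eps))$. The same statements hold after a cyclic permutation of the indices.

\section{Expansion in the Functions}\label{sec:fun}

Write $f_j=(1+\phi_j)h_j$. As in \cite{ChristSY}, we separate the small and large parts of the perturbation, setting $\phi_{j,\sharp}=\phi_j\mathbf 1_{|\phi_j|\le1}$ and $\phi_{j,\flat}=\phi_j-\phi_{j,\sharp}$. In this section, norms of these functions are taken with respect to $\lambda_j$. Let
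\[
\E=\sum_j\int|\phi_j|^2(1+|\phi_j|)^{p_j-2}\,d\lambda_j.
\]

\begin{proposition}\label{prop:fun}
There are $q\in(1,2)$ and $c,C,\kappa>0$ such that, if $\eps$ and $\E$ are small, then
\[
c\,\E-C\RR\le\log\Phi(\hh)-\log\Phi(\ff)\le C(\E+\eps^2),\qquad\RR:=\eps^2+\E^{1+\kappa}+\sum_j\|\phi_{j,\sharp}\|_q^2.
\]
\end{proposition}

\begin{proof}
Let $\varrho_0<1$ bound the correlations of the three Mehler kernels for all $\bp\in\K$. Nelson's hypercontractive inequality \cite{Nelson} states that
\begin{equation}\label{eq:nelson}
\iint F_1(v)F_2(w)\,\pi_0\le\|F_1\|_{L^{r_1}(\gamma_1)}\|F_2\|_{L^{r_2}(\gamma_3)}
\end{equation}
for $F_1,F_2\ge0$ and $r_1,r_2>1$ with $(r_1-1)(r_2-1)\ge\varrho_0^2$. Put $q=1+\varrho_0$. Fix $r_1>1$, smaller than $q$ and than every $p_j$, and so close to 1 that $r_2=1+\varrho_0^2/(r_1-1)\ge2$. Then $1/r_1+1/r_2>1$, and
\[
\|\phi_{j,\flat}\|_{r_1}^{r_1}\le\|\phi_{j,\flat}\|_{p_j}^{p_j}\le C\E,\qquad\|\phi_{j,\sharp}\|_{r_2}^{r_2}\le\|\phi_{j,\sharp}\|_2^2\le C\E.
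\]
For small $\kappa$, it follows that $\|\phi_j\|_{r_1}^2\le C\RR\le C'(\E+\eps^2)$.

Expand $\T(\ff)=\int\prod_j(1+\phi_{j,\sharp}+\phi_{j,\flat})\,d\Sigma$. By \eqref{eq:young}, a term containing both $\phi_{i,\flat}$ and $\phi_{j,\flat}$ is $O(\E^{1/p_i+1/p_j})$. This is $O(\RR)$, because $1/p_i+1/p_j>1$.

In every other term, at least two of the three factors are bounded by 1. If some $|x_j|$ exceeds $2\Lambda$, then at least two of $|x_1|,|x_2|,|x_3|$ exceed $\Lambda$. By \eqref{eq:young} and \eqref{eq:tail}, that region contributes $O(\eps^{10})$, so we may use \eqref{eq:crude} for any pair of variables.

Consider such a term in which at least two perturbations occur. Bound one factor by 1, keeping two perturbations and among them the factor $\phi_{i,\flat}$ if there is one. Apply \eqref{eq:nelson} to the conditional expectations of their absolute values given $v$ and $w$. The result is
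\[
O(\|\phi_{i,\sharp}\|_q\|\phi_{j,\sharp}\|_q)\qquad\text{or}\qquad O(\|\phi_{i,\flat}\|_{r_1}\|\phi_{j,\sharp}\|_{r_2})=O(\E^{1/r_1+1/r_2}),
\]
and both are $O(\RR)$.

For the linear terms, recall that $\int M(v,w)\gamma_3(w)dw=1$. Integrating \eqref{eq:crude} in $x_3$ therefore gives $\A^n(1+e_1)\lambda_1$, where $\|e_1\|_r=O(\eps)$ for each $r<\infty$. With $a_j=\int\phi_j\,d\lambda_j$, we get
\[
\int\phi_j\,d\Sigma=\A^na_j+O(\eps\|\phi_j\|_{r_1}+\eps^{10})=\A^na_j+O(\RR).
\]
Since $\T(\hh)=\A^n(1+O(\eps))$ and $|a_j|^2=O(\RR)$,
\[
\log|\T(\ff)|=\log|\T(\hh)|+\sum_j\operatorname{Re}a_j+O(\RR).
\]

On the other hand, $|1+z|^p-1-p\operatorname{Re}z\approx|z|^2(1+|z|)^{p-2}$ for $z\in\mathbb C$ and $p>1$. Hence
\[
\sum_j\log\|f_j\|_{L^{p_j}(G)}=\sum_j\operatorname{Re}a_j+\E'+O(\RR),\qquad\E'\approx\E.
\]
Subtracting the last two displays proves the proposition.
\end{proof}

\section{Completing the Proof}\label{sec:end}

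\begin{proof}[Proof of Theorem \ref{thm:main}]
For (ii), we may assume that $\eps$ and $\D(\ff,\hh)$ are small. Then $\|h_j\|_{p_j}\approx1$ and $\E\approx\D(\ff,\hh)$, so the claim follows from Propositions \ref{prop:curv} and \ref{prop:fun}.

Suppose (i) is false. Then there is a sequence of counterexamples, with $G$ second countable and the $f_j$ nowhere zero, whose $N$-th term violates (i) with $C=N$. Normalized $\eps$-diffuse triples always exist, and $\D\le12$ on normalized triples, so $\eps\to0$. Let $\hh$ be given by Proposition \ref{prop:key}. Then $\E\approx\D(\ff,\hh)\to0$, and $\phi_j=O_P(\eps)$ under $\lambda_j$. For each $\eta>0$, we thus have $|\phi_j|\le C_\eta\eps$ off a set of $\lambda_j$-measure at most $\eta$. By H\"older's inequality,
\[
\|\phi_{j,\sharp}\|_{L^q(\lambda_j)}\le C_\eta\eps+C\eta^{1/q-1/2}\E^{1/2}.
\]
Fixing $\eta$ small, we can absorb the terms of $\RR$ that involve $\E$ in Proposition \ref{prop:fun}. This leaves
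\[
\tfrac c2\,\E\le\log\Phi(\hh)-\log\Phi(\ff)+O(\eps^2).
\]
Since $\Phi(\ff)\ge(1-\eps^2)\A^n$, we obtain
\[
\tfrac c2\,\E+\log(\A^n/\Phi(\hh))=O(\eps^2).
\]
Both terms are nonnegative, by \eqref{eq:young}. The first gives $\D(\ff,\hh)=O(\eps^2)$. The second gives $\Scal=O(\eps^2)$, by Proposition \ref{prop:curv}. So $\hh$ is $O(\eps)$-diffuse, which is a contradiction for large $N$.
\end{proof}

\section{Variants and Consequences}\label{sec:var}

On nilpotent groups, the conclusion can be expressed in terms of the Lie algebra alone.

\begin{theorem}\label{thm:nil}
Let $G$ be a connected, simply connected nilpotent Lie group of dimension $n$, let $\bp\in\K$ and $0<\eps\le1$, and let $\ff$ be normalized with $\delta(\ff)\le\eps^2$. There are an inner product on $\mathfrak g$ and a functional $\xi\in\mathfrak g^*$ with
\[
|[Y,Y']|+|\xi([Y,Y'])|\le C\eps\,|Y||Y'|\qquad(Y,Y'\in\mathfrak g),
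\]
and a translate $\hh$ of a triple $\exp Y\mapsto c_je^{-|Y|^2/2\theta_j+i\xi(Y)}$, such that $\D(\ff,\hh)\le C\eps^2$. Here $C=C(n,\K)$.
\end{theorem}

\begin{proof}
We may assume $\eps$ is small, since otherwise $\xi=0$ and a large inner product will do. Apply Theorem \ref{thm:main}, and translate so that $o_j=e$. The subgroup $K$ is trivial, the metric is left-invariant, and the connection on $G\times\TT$ is $d\vartheta+\xi$ for a left-invariant form $\xi$. Thus $F(Y,Y')=-\xi([Y,Y'])$. For an orthonormal basis of a nilpotent Lie algebra, $\Scal=-\frac14\sum_{i,l}|[e_i,e_l]|^2$ \cite[Ch.~7]{Besse}. This gives the bound on brackets.

In exponential coordinates, Haar measure is Lebesgue measure, and the metric is $\mathrm{Id}+O(\eps|Y|)$ for $|Y|\le\eps^{-1/2}$. For $|Y|\le\Lambda$, we therefore have $d(e,\exp Y)^2=|Y|^2+O(\eps|Y|^3)$. By Stokes' theorem, the integral of $\xi$ along the minimizing geodesic differs by $O(\eps|Y|^2)$ from its integral $\xi(Y)$ along the one-parameter subgroup. The region $|Y|>\Lambda$ is negligible as in \eqref{eq:tail}. So the two kinds of Gaussian triple differ by $O(\eps^2)$ in $\D$.
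\end{proof}

On $\mathbb H^d$, a shear puts the inner product in the form $|Lx|^2+at^2$, and a modulation in $x$ reduces $\xi$ to $bt$. The bound on brackets then reads $\max(a^{1/2},|b|)\|L^{-T}JL^{-1}\|\le C\eps$, where $J$ is the symplectic matrix. After a symplectic change of variables, $\|L^{-T}JL^{-1}\|=\|L^{-1}\|^2$. We recover Theorem \ref{thm:oneill}, with constants that stay bounded as $p_j$ crosses 2, and with \eqref{eq:Lp} as its continuation to $p_j>2$.

\begin{theorem}
For every locally compact group $G$ and every admissible $\bp$, the maximizers of \eqref{eq:young} are exactly the $0$-flat Gaussian triples. They exist if and only if some open subgroup of $G$ acts properly, transitively and isometrically on Euclidean space $\R^n$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:curv}, $0$-flat Gaussian triples are maximizers. A $0$-flat geometry gives an action of the stated kind. Conversely, a group with such an action has polynomial growth and so is unimodular. With the trivial bundle, it induces a $0$-flat geometry.

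Let $\ff$ be a normalized maximizer. By Theorem \ref{thm:main}, it is the limit of $\eps_N$-diffuse Gaussian triples $\hh^N$, with $\eps_N\to0$. Put $\psi=f_1^{\langle p_1/2\rangle}$, and define $\psi_N$ in the same way from $h_1^N$. By Lemma \ref{lem:normal} and \eqref{eq:tail},
\[
\langle\psi_N,g\psi_N\rangle=e^{-d_N(o_1,go_1)^2/8\sigma_1}\,W_N(\hat o_1,g\hat o_1)+o(1)
\]
uniformly in $g$. The left side converges uniformly to $\langle\psi,g\psi\rangle$, which is continuous and vanishes at infinity. Write this limit as $e^{-\ell(g)^2/8\sigma_1}\omega(g)$ with $|\omega|=1$.

Then $G_1=\{\ell<\infty\}$ is an open subgroup, and $\ell(g^{-1}g')$ is a proper left-invariant pseudometric on it. The associated metric space is the pointed Gromov--Hausdorff limit of the spaces $X_N$, which is $\R^n$. The holonomy of bounded triangles tends to 1, so $\omega$ is a character of $G_1$. We obtain a $0$-flat geometry, and the functions $g\mapsto\Gamma_j(\hat o_1,g\hat o_1)$ converge uniformly to the corresponding functions for it.

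Write $o_j=g_j^No_1$. The $g_j^N$ stay in a compact set, because $h_1^N$ and $h_3^N$ converge in norm to nonzero limits. Along a subsequence they converge, and so $\ff$ is a Gaussian triple for the limiting geometry.
\end{proof}

We close by showing that the exponents in \eqref{eq:Lp} cannot be improved on any group with $n\ge1$.

\begin{proposition}
Fix $G$ with $n(G)\ge1$, an admissible $\bp$ and an index $j$. As $\eps\to0$, there are normalized triples $\ff$ with $\delta(\ff)=O(\eps^2)$ such that
\[
\liminf\eps^{-2}\|f_j-h_j'\|_{p_j}^{\max(2,p_j)}>0
\]
for every family $\hh'$ of $o(1)$-flat Gaussian triples.
\end{proposition}

\begin{proof}
We modify the $j$-th member of a normalized $\eps$-diffuse triple $\hh$. If $p_j\le2$, round $\log|h_j|$ to the nearest point of $\eps\mathbb Z$. If $p_j>2$, double $h_j$ on a set $E$ with $\lambda_j(E)=\eps^2$ on which $|h_j|\ge\frac34\|h_j\|_\infty$. In both cases $\D(\ff,\hh)=O(\eps^2)$. Normalizing $f_j$ multiplies it by $1+o(1)$, and multiplying $h_j$ and $h_j'$ by the same constant does not affect the argument. So $\delta(\ff)=O(\eps^2)$ by Theorem \ref{thm:main}(ii).

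We may assume $\|h_j'-h_j\|_{p_j}\to0$. By Lemma \ref{lem:normal}, the law of $\log(\|h_j'\|_\infty/|h_j'|)$ under $|h_j'|^{p_j}dx$ converges in total variation to a fixed absolutely continuous law. The same holds for $h_j$, with the same limit. It follows that $\log|h_j'|$ is at distance at least $\eps/4$ from $\eps\mathbb Z$ with probability tending to $1/2$. In the first case, this gives $\|f_j-h_j'\|_{p_j}\ge c\eps$. It also follows that $\|h_j'\|_\infty/\|h_j\|_\infty\to1$. In the second case, this gives $|f_j-h_j'|\ge|h_j|/3$ on $E$, and hence $\|f_j-h_j'\|_{p_j}^{p_j}\ge c\eps^2$.
\end{proof}

\end{document}
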